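\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\CAT}{CAT}

\newtheorem*{Theorem*}{Theorem}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Fact}[Theorem]{Fact}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Generalized Envelopes and Convex Geodesics]{Generalized Envelopes
and Convex Geodesics in the Thurston Metric on Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A hyperbolic surface lies on a Thurston geodesic from $X$ to $Y$ when its
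length function is squeezed between suitable multiples of those of $Y$ and
$X$. We show that a hyperbolic surface can be squeezed between any two
ordered length functions that satisfy opposite forms of Ptolemy's
inequality. In particular, if a closed surface of curvature at least $-1$
dominates a non-elementary action on a $\CAT(-1)$ space, then some
hyperbolic surface lies between the two. To prove this, we first show that
extremal geodesic currents are laminations, and then apply convex duality.
We deduce that any two points of Teichm\"uller space are joined by a
Thurston geodesic along which every length function is \textbf{convex} in
the stretch factor. We also deduce that every maximal representation into
$\mathrm{Sp}(2n,\R)$ dominates a Fuchsian one, with the sharp constant.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a closed oriented surface $S$ of genus at least two, with fundamental
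group $\Gamma$ and Teichm\"uller space $\mc T(S)$. In this paper, we isolate
a general principle behind the existence of geodesics for the Thurston
metric $d_{Th}$. We then use it to find geodesics along which all lengths
are convex, and to compare representations of higher rank with hyperbolic
surfaces.

Write $l_X:\Gamma\to\R$ for the length function of a surface or of an
isometric action $X$. If $X,Y\in\mc T(S)$ and $T=d_{Th}(X,Y)$, then the
points reached at time $t$ by geodesics from $X$ to $Y$ form the
cross-section
\begin{equation}\label{eq:env}
  \Env_t(X,Y)=\{Z\in\mc T(S): e^{t-T}l_Y\le l_Z\le e^t l_X\}
\end{equation}
of the \textit{geodesic envelope}. Thurston \cite{Thu86} showed that this set
is non-empty by concatenating stretch paths. Envelopes for the once-punctured
torus were described in \cite{DLRT20}, and Bar-Natan \cite{BN23} bounded
their width for that surface and for the four-times punctured sphere. For
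closed surfaces, Pan and Wolf \cite{PW24} proved that envelopes are
contractible and vary continuously. See \cite{LMRT24,CT25} for their coarse
geometry.

The upper bound in \eqref{eq:env} comes from a metric of curvature at least
$-1$, and the lower bound from a metric of curvature at most $-1$. We prove
that nothing more is needed to find $Z$:

\begin{Theorem}\label{thm:factor}
Let $M$ be a Riemannian metric on $S$ of curvature at least $-1$, and let
$W$ be a complete $\CAT(-1)$ space with a non-elementary isometric action of
$\Gamma$. The following are equivalent:
\begin{enumerate}
\item $l_W\le l_M$.
\item There is an equivariant $1$-Lipschitz map $\tilde M\to W$.
\item There are $Z\in\mc T(S)$ and equivariant $1$-Lipschitz maps
$\tilde M\to\tilde Z\to W$.
\end{enumerate}
\end{Theorem}

The new statement is (3). For hyperbolic spaces, the equivalence of (1) and
(2) is due to Thurston \cite{Thu86} and to Gu\'eritaud and Kassel
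\cite{GK17}. Each map in (3) was known to exist on its own: the first by the
Ahlfors--Schwarz lemma, and the second by the domination theorems of
\cite{GKW15,DT16,MB}. The point is that a single $Z$ serves for both. In the
abstract of \cite{Thu86}, Thurston suggests that his theory should have a
version for all Riemannian surfaces, with a proof resting on convexity and
duality. An analytic duality for hyperbolic surfaces was developed in
\cite{DU22}. Theorem \ref{thm:factor} gives a Riemannian version of the
existence of geodesics, and its proof uses neither stretch maps nor harmonic
maps.

Curvature enters only through an inequality for four distant points in cyclic
order. We call a length function \textit{upper} if the distances defining it
asymptotically satisfy
\[
  e^{(D_{12}+D_{34})/2}+e^{(D_{23}+D_{14})/2}\le e^{(D_{13}+D_{24})/2},
\]
and \textit{lower} if they satisfy the opposite inequality (see Definition
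\ref{def:upper}). Hyperbolic surfaces give equality, by Ptolemy's theorem.
Our main result is:

\begin{Theorem}\label{thm:main}
Let $\psi$ be a lower length function and $\phi$ an upper length function,
with $\psi\le\phi$. Then the \textbf{generalized envelope}
$\{Z\in\mc T(S):\psi\le l_Z\le\phi\}$ is non-empty, compact and connected.
\end{Theorem}

The same method extends the existence of stretch paths, which is the case
$\phi=e^tl_X$ of:

\begin{Proposition}\label{prop:realize}
For every upper length function $\phi$ and every measured lamination $\nu$,
there is $Z\in\mc T(S)$ with $l_Z\le\phi$ and $l_Z(\nu)=\phi(\nu)$.
\end{Proposition}

Length functions are convex along earthquakes \cite{Ker83} and
Weil--Petersson geodesics \cite{Wol87}. This fails for the Teichm\"uller
metric \cite{LR11}, which even has non-convex balls \cite{FR18}. For the
Thurston metric, convexity in shearing co-ordinates \cite{BBFS13,The14} covers
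stretch paths, but these join only exceptional pairs of points. In Section
\ref{sec:convex}, we apply Theorem \ref{thm:main} to affine combinations of
hyperbolic length functions to show:

\begin{Theorem}\label{thm:convex}
Any distinct $X,Y\in\mc T(S)$ are joined by a Thurston geodesic
$G:[0,T]\to\mc T(S)$ such that, for every $\gamma\in\Gamma$, the length
$l_{G(t)}(\gamma)$ is a convex function of $e^t$. This geodesic is $C^1$ on
$(0,T)$, and it stays in every ball $\{Z:d_{Th}(O,Z)\le R\}$ that contains
$X$ and $Y$.
\end{Theorem}

Finally, we turn to higher rank. Let $\lambda_1\ge\lambda_2\ge\cdots$ denote
the moduli of the eigenvalues of a matrix.

\begin{Theorem}\label{thm:higher}
Let $\phi$ be one of the following:
\begin{enumerate}
\item $\phi(\gamma)=\frac2n\sum_{i=1}^n\log\lambda_i(\rho(\gamma))$, where
$\rho:\Gamma\to\mathrm{Sp}(2n,\R)$ is maximal.
\item $\phi(\gamma)=\frac12\log\big(\lambda_1(\rho(\gamma))/
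\lambda_n(\rho(\gamma))\big)$, where $\rho:\Gamma\to\mathrm{PSL}(n,\R)$ is
Hitchin and $n\ge3$.
\end{enumerate}
Then $\phi$ is upper, and there is $Z\in\mc T(S)$ with $l_Z\le\phi$.
Moreover, $Z$ can be chosen so that equality holds on all the curves of any
given pants decomposition.
\end{Theorem}

The constant in (1) is sharp for every $n$, as a sum of $n$ copies of a
Fuchsian representation shows. The inequality in (1) was proved for $n=2$ by
Collier, Tholozan and Toulisse \cite{CTT19}, and the one in (2) for $n=3$ by
Tholozan \cite{Tho17}. Their proofs use maximal surfaces and affine spheres,
and we know of no earlier proof beyond rank two. We do not claim that the
constant in (2) is sharp for $n\ge4$.

Several of our ingredients have a history. Thurston used cut-and-paste
arguments to show that maximally stretched curves do not cross \cite{Thu86}.
Bonahon characterized hyperbolic structures among currents by Ptolemy's
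equality \cite{Bon88}. The lower inequality is an asymptotic form of the strong
hyperbolicity of \cite{NS16}, and cross-ratio inequalities related to the upper
one underlie the collar lemmas of \cite{LZ17,BP17}.

\medskip
\noindent\textbf{Organization.} Section \ref{sec:background} collects what we
need about currents and Gromov hyperbolic spaces. In Section
\ref{sec:kernels}, we define upper and lower length functions and give the
basic examples. Theorem \ref{thm:main}, Proposition \ref{prop:realize} and
Theorem \ref{thm:factor} are proved in Section \ref{sec:envelope}. Sections
\ref{sec:convex} and \ref{sec:higher} contain the proofs of Theorems
\ref{thm:convex} and \ref{thm:higher}.

\section{Background}\label{sec:background}

\subsection{Length Functions \& the Thurston Metric}

If $\Gamma$ acts by isometries on a metric space $W$, its \textbf{length
function} is $l_W(\gamma)=\lim_k d_W(w,\gamma^kw)/k$. For a Riemannian metric
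$M$ on $S$, we write $l_M$ for the length function of the universal cover
$\tilde M$. Inequalities between length functions are always meant on all of
$\Gamma$. The \textbf{Thurston metric} is
\[
  d_{Th}(X,Y)=\log\sup_{\gamma\ne1}\frac{l_Y(\gamma)}{l_X(\gamma)}.
\]
By \cite{Thu86}, the supremum is unchanged if only simple curves are used, and
$d_{Th}$ is an asymmetric metric. Moreover, every non-zero tangent vector to
$\mc T(S)$ increases the length of some curve to first order. The sets
$\{Z:l_Z\le Cl_X\}$ are compact.

We fix a reference point $X_0\in\mc T(S)$, put $l_0=l_{X_0}$, and identify
$\tilde S$ with $\tilde X_0=(\HH^2,d)$. We also fix a point $o\in\HH^2$ and a
bounded set $\Omega\ni o$ that meets each $\Gamma$-orbit exactly once. For
$x\in\HH^2$, let $g_x\in\Gamma$ be the element with $x\in g_x\Omega$.

\subsection{Currents \& Laminations}

A \textbf{geodesic current} is a finite measure on $T^1X_0$ that is invariant
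under the geodesic flow and under the flip $u\mapsto-u$. Let $\mc P$ be the
weak-$*$ compact set of currents of mass one. Each $\gamma\ne1$ determines a
current $\hat\gamma\in\mc P$, equidistributed on its closed geodesic. A current
whose support contains no two crossing geodesics is a \textbf{measured
lamination}. We count the zero current as a measured lamination.

\begin{Fact}\label{fact:currents}
The currents $\hat\gamma$ are dense in $\mc P$. Each $l_Z$ extends to a linear
function on currents, positive on $\mc P$, with
$l_Z(\hat\gamma)=l_Z(\gamma)/l_0(\gamma)$. The function $Z\mapsto l_Z(\mu)$ is
smooth, and both it and its differential $dl_Z(\mu)\in T^*_Z\mc T(S)$ are
continuous in $(Z,\mu)$.
\end{Fact}

This is in \cite{Bon88}, apart from the statement on derivatives, which follows
as in \cite{Ker85}. Indeed, the functions $Z\mapsto l_Z(\hat\gamma)$ extend
holomorphically to quasi-Fuchsian space, with positive real part and with value
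$1$ at $X_0$. They therefore form a normal family, and pointwise convergence on
$\mc T(S)$ implies locally uniform convergence of derivatives.

\begin{Fact}\label{fact:injective}
If $\nu,\nu'$ are measured laminations and $dl_Z(\nu)=dl_Z(\nu')$ at some
$Z\in\mc T(S)$, then $\nu=\nu'$.
\end{Fact}

This follows from \cite[Theorem 5.1]{Thu86}, which says that
$\nu\mapsto dl_Z(\nu)/l_Z(\nu)$ embeds the space of projective measured
laminations as the boundary of a convex neighbourhood of $0$ in
$T^*_Z\mc T(S)$.

\subsection{Chains in Hyperbolic Spaces}

Let $W$ be a complete $\CAT(-1)$ space, and write
$(x|y)_w=\frac12(d_W(x,w)+d_W(y,w)-d_W(x,y))$. There is a universal $\delta$
with $(x|y)_w\ge\min\{(x|z)_w,(z|y)_w\}-\delta$ for all $x,y,z,w$. An action on
$W$ is \textbf{non-elementary} if it has two loxodromic elements with disjoint
fixed point sets. It then has three such elements. The next two lemmas are
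standard, and we include their short proofs.

\begin{Lemma}\label{lem:chain}
Let $x_0,\dots,x_n\in W$, with $n\ge2$, satisfy
$(x_{i-1}|x_{i+1})_{x_i}\le K$ and $d_W(x_i,x_{i+1})>2K+2\delta$ for all $i$.
Then $(x_0|x_n)_{x_1}\le K+\delta$, and
\[
  d_W(x_0,x_n)\ge\sum_i d_W(x_i,x_{i+1})-2(n-1)(K+\delta).
\]
\end{Lemma}

\begin{proof}
The case $n=2$ is clear. For $n>2$, induction gives
$(x_1|x_n)_{x_2}\le K+\delta$, so $(x_2|x_n)_{x_1}>K+\delta$. Since
$(x_0|x_2)_{x_1}\le K$, hyperbolicity forces $(x_0|x_n)_{x_1}\le K+\delta$. The
second inequality follows from the first by induction.
\end{proof}

\begin{Lemma}\label{lem:closing}
For a non-elementary action of $\Gamma$ on $W$ and $w\in W$, there are a finite
set $E\subset\Gamma$ and a constant $C$ such that
$d_W(w,gw)\le\max_{f\in E}l_W(gf)+C$ for all $g\in\Gamma$.
\end{Lemma}

\begin{proof}
Taking high powers of three loxodromics with disjoint fixed point sets, we find
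$K$ and $E=\{f_1,f_2,f_3\}$ such that $d_W(w,f_iw)>2K+2\delta$, and such that
$(f_iw|f_jw)_w$ and $(f_i^{-1}w|f_j^{-1}w)_w$ are at most $K-\delta$ for
$i\ne j$. Put $C=2K+2\delta$. We may assume that $d_W(w,gw)>C$.

At most one $f\in E$ has $(g^{-1}w|fw)_w>K$, and at most one has
$(gw|f^{-1}w)_w>K$. For a remaining $f$, Lemma \ref{lem:chain} applies to
$w,gw,gfw,gfgw,\dots$ and gives $l_W(gf)\ge d_W(w,gw)+d_W(w,fw)-2C$.
\end{proof}

\section{Upper and Lower Length Functions}\label{sec:kernels}

In this section, we define the two classes of functions in Theorem
\ref{thm:main}. We will need differences of metrics as well as metrics, so we
start with a class of functions that contains both.

\subsection{Kernels}

\begin{Definition}
A \textbf{kernel} is a symmetric, $\Gamma$-invariant function
$D:\HH^2\times\HH^2\to\R$ such that, for some constant $C$:
\begin{itemize}
\item[(K1)] $|D(x,y)-D(x',y)|\le C$ whenever $d(x,x')\le1$.
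\item[(K2)] $D(x,z)\le D(x,y)+D(y,z)+C$ whenever $y$ lies on the segment
$[x,z]$.
\end{itemize}
Its length function is $l_D(\gamma)=\lim_kD(x,\gamma^kx)/k$. A kernel $D$ is
\textbf{additive} if $-D$ is also a kernel. It is \textbf{tame} if there are a
finite set $E\subset\Gamma$ and a constant $C'$ with
$D(o,go)\le\max_{f\in E}l_D(gf)+C'$ for all $g\in\Gamma$.
\end{Definition}

The limit exists for $x$ on the axis of $\gamma$ by (K2). By (K1), it does not
depend on $x$, and $|l_D|\le Cl_0$. Additive kernels form a vector space.

\begin{Lemma}\label{lem:additive}
An additive kernel $D$ is tame, and $l_D$ extends to a continuous linear
function on currents with $l_D(\hat\gamma)=l_D(\gamma)/l_0(\gamma)$.
\end{Lemma}

\begin{proof}
Apply Lemma \ref{lem:closing} to $\HH^2$. For each $g$, it gives $h=gf$ with
$f\in E$ and $d(o,ho)\le l_0(h)+O(1)$. Since $X_0$ has positive systole, either
$h=1$ or the axis of $h$ contains a point $x$ at bounded distance from $o$.
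Additivity gives $D(x,hx)=l_D(h)+O(1)$. In both cases, (K1) gives
$D(o,go)=l_D(h)+O(1)$, so $D$ is tame.

For $T\ge1$ and $u\in T^1X_0$, let $D_T(u)$ be the value of $D$ on the endpoints
of a lift of the geodesic segment of length $T$ starting at $u$. By (K1) and a
partition of unity, there is a continuous $f_T$ with $|f_T-D_T|\le2C$. Cut a
long segment of the axis of $\gamma$ into pieces of length $T$, use additivity,
and average over the position of the first cut. In the limit, this gives
\[
  \frac{l_D(\gamma)}{l_0(\gamma)}=\frac1T\int f_T\,d\hat\gamma+O(1/T),
\]
uniformly in $\gamma$. As the $\hat\gamma$ are dense, the continuous linear
functions $\mu\mapsto\frac1T\int f_T\,d\mu$ converge uniformly on $\mc P$ as
$T\to\infty$. Their limit is the required extension.
\end{proof}

For a quadruple $(x_1,x_2,x_3,x_4)$ of points in $\HH^2$, write
$D_{ij}=D(x_i,x_j)$ and
\begin{align*}
  a_D&=\tfrac12(D_{13}+D_{24}-D_{12}-D_{34}),\\
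  b_D&=\tfrac12(D_{13}+D_{24}-D_{23}-D_{14}),\\
  P_D&=e^{-a_D}+e^{-b_D}.
\end{align*}
A \textbf{crossing sequence} is a sequence of quadruples converging to four
distinct points $\zeta_1,\dots,\zeta_4\in\partial\HH^2$ such that the geodesics
$\zeta_1\zeta_3$ and $\zeta_2\zeta_4$ cross. Along such a sequence, all six
segments $[x_i,x_j]$ pass at bounded distance from $o$. If $D$ is additive, it
follows that $D_{ij}=D(x_i,o)+D(o,x_j)+O(1)$, so that $a_D$ and $b_D$ stay
bounded.

\begin{Definition}\label{def:upper}
Let $D$ be a kernel.
\begin{itemize}
\item $D$ is \textbf{upper} if it is an additive pseudometric,
$l_D\ge\eps l_0$ for some $\eps>0$, and $\limsup P_D\le1$ along every crossing
sequence.
\item $D$ is \textbf{lower} if it is tame and $\liminf P_D\ge1$ along every
crossing sequence.
\end{itemize}
An \textbf{upper} (resp.\ \textbf{lower}) \textbf{length function} is the length
function of an upper (resp.\ lower) kernel.
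\end{Definition}

A lower length function is allowed to take negative values.

\begin{Lemma}\label{lem:bounded-below}
If $D$ is upper, $D'$ is lower and $l_{D'}\le l_D$, then $D-D'$ is bounded
below.
\end{Lemma}

\begin{proof}
By tameness and the triangle inequality for $D$, there is $f\in E$ with
\[
  D'(o,go)\le l_D(gf)+O(1)\le D(o,gfo)+O(1)\le D(o,go)+O(1).
\]
Invariance and (K1) extend this bound to all pairs of points.
\end{proof}

\subsection{Curvature Bounds}

\begin{Lemma}\label{lem:riemannian}
If $M$ is a Riemannian metric on $S$ of curvature at least $-1$, then the
distance $D_M$ on $\tilde M$ is an upper kernel.
\end{Lemma}

\begin{proof}
The metrics $D=D_M$ and $d$ are bi-Lipschitz. By the Morse lemma, a minimizing
segment in $\tilde M$ is at bounded Hausdorff distance from the hyperbolic
segment with the same endpoints. So $D$ is an additive kernel with
$l_D\ge\eps l_0$.

Take a crossing sequence. The hyperbolic segments $[x_1,x_3]$ and $[x_2,x_4]$
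eventually cross, and the endpoints of each are far from the other. Hence
minimizing segments in $\tilde M$ from $x_1$ to $x_3$ and from $x_2$ to $x_4$
also meet, at a point $p$ that stays in a bounded set. Thus
$r_i=D(p,x_i)\to\infty$. Let $\theta$ be the angle at $p$ between the segments
to $x_1$ and to $x_2$. Toponogov's hinge comparison gives
\[
  e^{D_{12}}\le2(\cosh r_1\cosh r_2-\sinh r_1\sinh r_2\cos\theta)
  =e^{r_1+r_2}\Big(\frac{1-\cos\theta}2+o(1)\Big).
\]
The same estimate holds for $D_{34}$, and it holds for $D_{23}$ and $D_{14}$
with $\pi-\theta$ in place of $\theta$. Since $D_{13}+D_{24}=\sum r_i$, we get
$P_D\le\frac{1-\cos\theta}2+\frac{1+\cos\theta}2+o(1)$.
\end{proof}

\begin{Lemma}\label{lem:cat}
For a non-elementary action on a complete $\CAT(-1)$ space $W$ and $w\in W$, the
function $D_W(x,y)=d_W(g_xw,g_yw)$ is a lower kernel with length function $l_W$.
\end{Lemma}

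\begin{proof}
It is a kernel by the triangle inequality, and it is tame by Lemma
\ref{lem:closing}. Nica and \v Spakula \cite{NS16} proved that any four points
of a $\CAT(-1)$ space satisfy
\[
  e^{-(w_1|w_3)_{w_4}}\le e^{-(w_1|w_2)_{w_4}}+e^{-(w_2|w_3)_{w_4}}.
\]
After dividing by the left side, this reads $P_{D_W}\ge1$.
\end{proof}

\subsection{Affine Combinations}

\begin{Lemma}\label{lem:combinations}
Let $Z\in\mc T(S)$, let $\phi,\phi'$ be upper, and let $\psi$ be lower. Then:
\begin{enumerate}
\item $l_Z$ is both upper and lower.
\item $c\phi$ is upper for $c\ge1$, and $c\psi$ is lower for $0<c\le1$.
\item $(1-s)\phi+s\phi'$ is upper for $0\le s\le1$.
\item $(1+s)l_Z-s\phi$ is lower for $s\ge0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The distance $D_Z$ on $\tilde Z$ is upper by Lemma \ref{lem:riemannian}. It is
tame by Lemma \ref{lem:additive}, and $P_{D_Z}\ge1$ because $\tilde Z$ is
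$\CAT(-1)$. This proves (1). For (2), note that $P_{cD}\le P_D^c$ if $c\ge1$, and
$P_{cD}\ge P_D^c$ if $0<c\le1$. Since $a_D$ and $b_D$ are linear in $D$, the
quantity $P_D$ is convex in $D$, which gives (3).

For (4), let $\phi=l_D$ with $D$ upper, and put $D'=(1+s)D_Z-sD$. This kernel is
additive, and hence tame. As $D_Z=\frac1{1+s}D'+\frac s{1+s}D$, convexity gives
$P_{D'}\ge(1+s)P_{D_Z}-sP_D$. So $\liminf P_{D'}\ge1$ along crossing sequences.
\end{proof}

\section{The Generalized Envelope}\label{sec:envelope}

In this section, we prove Theorem \ref{thm:main}. We first show that a lower
length function can touch a strictly enlarged upper one only along a lamination.
Together with Fact \ref{fact:injective}, this lets us improve any surface that
is not yet in the generalized envelope. We finish by passing from lengths to
Lipschitz maps.

\subsection{Tight Currents}

Throughout this subsection, $D$ is an upper kernel, $D'$ is a lower kernel, and
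$c>1$ satisfies $l_{D'}\le c\,l_D$. We put $F=cD-D'$ and $l_F=c\,l_D-l_{D'}$. By
Lemma \ref{lem:bounded-below} applied to $cD$, there is $B$ with $F\ge-B$.

\begin{Definition}
A current $\mu\in\mc P$ is \textbf{tight} for the inequality
$l_{D'}\le c\,l_D$ if there are $\gamma_k\in\Gamma$ with $\hat\gamma_k\to\mu$
and $l_F(\gamma_k)/l_0(\gamma_k)\to0$.
\end{Definition}

\begin{Proposition}\label{prop:tight}
Every finite positive combination of tight currents is a measured lamination.
\end{Proposition}

We will show that resolving a crossing lowers $F$ by a definite amount, and then
resolve so many crossings that $F$ falls below $-B$.

For a path $\sigma$ in $X_0$, let $F(\sigma)$ be the value of $F$ on the
endpoints of a lift. An \textbf{$(R,\theta)$-path} is a finite piecewise geodesic
path in $X_0$ whose edges have length at least $R$, and whose consecutive edges
meet at angle at least $\theta$. Here an angle of $\pi$ means that the path goes
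straight.

An \textbf{$(R,\theta)$-cross} consists of four $(R,\theta)$-paths
$\sigma_1,\dots,\sigma_4$ that leave a common point in directions $u,v,-u,-v$,
where the angle between $u$ and $v$ lies in $[\theta,\pi-\theta]$. For $i\ne j$,
let $\sigma_{ij}$ be the reverse of $\sigma_i$ followed by $\sigma_j$. This is
again an $(R,\theta)$-path.

\begin{Lemma}\label{lem:surgery}
For each $\theta\in(0,\pi/2)$ there are $R,\eps>0$ such that every
$(R,\theta)$-cross satisfies
\[
  \min\{F(\sigma_{12})+F(\sigma_{34}),\,F(\sigma_{23})+F(\sigma_{14})\}
  \le F(\sigma_{13})+F(\sigma_{24})-\eps.
\]
\end{Lemma}

\begin{proof}
Suppose not, and take counterexamples with $R\to\infty$ and $\eps\to0$. Lift each
cross so that its centre $p$ lies in $\Omega$, and pass to a subsequence along
which $p$, $u$ and $v$ converge. Let $x_i$ be the far endpoint of the lift of
$\sigma_i$, and let $y_i$ be the end of its first edge.

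The angle condition bounds the Gromov product at each vertex by a constant
$K(\theta)$. By Lemma \ref{lem:chain},
$(y_i|x_i)_p\ge R-K(\theta)-\delta$ for large $R$. Hence the $x_i$ converge to the
endpoints of the four limiting rays, and they form a crossing sequence. By
assumption, $\limsup a_F\le0$ and $\limsup b_F\le0$ along it.

Since $D$ is additive, we may assume that $a_D\to a$ and $b_D\to b$, with $a$ and
$b$ finite. Since $D$ is upper, $e^{-a}+e^{-b}\le1$, and so $a,b>0$. Now
$a_{D'}=ca_D-a_F$ and $b_{D'}=cb_D-b_F$. Therefore
\[
  \limsup P_{D'}\le e^{-ca}+e^{-cb}<1,
\]
which is impossible because $D'$ is lower.
\end{proof}

We now prove Proposition \ref{prop:tight}:

\begin{proof}
Let $\mu$ and $\mu'$ be tight, and possibly equal. We must show that no geodesic
in the support of $\mu$ crosses one in the support of $\mu'$. Suppose otherwise.
Then there are $\theta,q>0$ and flip-invariant open sets $U,V\subset T^1X_0$ such
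that:
\begin{itemize}
\item $\mu(U)>q$ and $\mu'(V)>q$.
\item For all $u\in U$ and $v\in V$, the geodesic segments of length $2$ centred
at $u$ and at $v$ cross at an angle in $[\theta,\pi-\theta]$.
\end{itemize}
Take $R$ and $\eps$ from Lemma \ref{lem:surgery}, and fix $\eta>0$ with
$3\eta<\eps q/(2R+4)$.

By tightness, there are $\alpha,\beta\in\Gamma$ with $\hat\alpha(U)>q$,
$\hat\beta(V)>q$, $l_F(\alpha)<\eta\,l_0(\alpha)$ and
$l_F(\beta)<\eta\,l_0(\beta)$. Let $I,J:[0,T]\to X_0$ be unit speed geodesic
segments running around $\alpha$ and $\beta$. For all large $T$, we have
$F(I),F(J)\le\eta T$. Moreover, the times in $[R+1,T-R-1]$ at which the velocity
of $I$ lies in $U$ have measure at least $qT$. So we can choose
$m=\lceil qT/(2R+4)\rceil$ such times $s_1<\dots<s_m$, with gaps of at least
$R+2$. Choose $t_1<\dots<t_m$ for $J$ and $V$ in the same way, and set
$s_0=t_0=-1$.

We start with three paths: one copy of $I$ and \textit{two} copies of $J$. We
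will cut and reconnect them $m$ times, so that after $k$ steps:
\begin{itemize}
\item We have three $(R,\theta)$-paths, and the sum of their $F$-values is at
most $3\eta T-k\eps$.
\item The tail $I|_{[s_k+1,T]}$ and the two copies of the tail
$J|_{[t_k+1,T]}$ appear as non-overlapping geodesic subsegments of these paths.
Their terminal points are three of the six ends of the paths.
\end{itemize}

This holds for $k=0$. Suppose that it holds after $k-1$ steps. The path containing
the tail of $I$ has only two ends, so one of the tails of $J$ lies on a different
path. These two tails cross at parameters within $1$ of $s_k$ and of $t_k$. Cut
both paths there. By the spacing of the chosen times, the four edges at the cut
have length at least $R$, so the four pieces form an $(R,\theta)$-cross. By Lemma
\ref{lem:surgery}, we can reconnect them into two $(R,\theta)$-paths while
lowering the sum of the $F$-values by at least $\eps$. The three shorter tails are
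untouched, which completes the step.

After $m$ steps, we obtain
\[
  -3B\le3\eta T-m\eps\le\Big(3\eta-\frac{\eps q}{2R+4}\Big)T.
\]
This is false for large $T$.
\end{proof}

\subsection{Proving Theorem \ref{thm:main}}

Let $\psi\le\phi$ be as in the theorem. By Lemma \ref{lem:additive}, $\phi$
extends to a continuous linear function on currents, and it is positive on
$\mc P$. The function $\psi$ need not extend continuously, so we use the closure
of its graph:
\[
  \mc K=\overline{\{(\hat\gamma,\psi(\gamma)/l_0(\gamma)):\gamma\ne1\}}
  \subset\mc P\times\R.
\]
This set is compact, and
\begin{equation}\label{eq:K}
  y\le\phi(\mu)\quad\text{for all }(\mu,y)\in\mc K.
\end{equation}
Define
\[
  H(Z)=\max_{(\mu,y)\in\mc K}\ \max\Big\{\frac{l_Z(\mu)}{\phi(\mu)},\
  \frac{y}{l_Z(\mu)}\Big\}.
\]
The generalized envelope is $\{H\le1\}$. The function $H$ is continuous, and its
sublevel sets are compact because $l_Z\le H(Z)\phi\le CH(Z)l_0$. By Fact
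\ref{fact:currents}, $H$ is the maximum of a compact family of functions whose
values and differentials are jointly continuous. We call a member of this family
\textbf{active} at $Z$ if it attains the maximum there.

\begin{Lemma}\label{lem:descent}
If $H(Z)>1$, then there is $v\in T_Z\mc T(S)$ along which every function active
at $Z$ has negative derivative.
\end{Lemma}

\begin{proof}
Put $c=H(Z)$, so that $l_Z\le c\phi$ and $\psi\le c\,l_Z$. Consider the compact
sets
\[
  A=\{\mu\in\mc P:l_Z(\mu)=c\phi(\mu)\},\qquad
  A'=\{\mu\in\mc P:(\mu,c\,l_Z(\mu))\in\mc K\}.
\]
We need a vector $v$ on which $dl_Z(\mu)$ is negative for $\mu\in A$ and positive
for $\mu\in A'$. If there is none, then $0$ lies in the convex hull of the compact
set $dl_Z(A)\cup-dl_Z(A')$. This means that $dl_Z(\nu)=dl_Z(\nu')$, where $\nu$
and $\nu'$ are finite non-negative combinations of elements of $A$ and of $A'$
respectively, not both zero.

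Recall that $l_Z$ is both upper and lower. The currents in $A$ are tight for
$l_Z\le c\phi$, and those in $A'$ are tight for $\psi\le c\,l_Z$. By Proposition
\ref{prop:tight}, both $\nu$ and $\nu'$ are measured laminations. So
$\nu=\nu'\ne0$, by Fact \ref{fact:injective}.

By linearity, $l_Z(\nu)=c\phi(\nu)$. By \eqref{eq:K} and linearity,
$c\,l_Z(\nu')\le\phi(\nu')$. Together these give $c^2\le1$, a contradiction.
\end{proof}

We now prove Theorem \ref{thm:main}:

\begin{proof}
The vectors satisfying the conclusion of Lemma \ref{lem:descent} form a convex
set in each tangent space. They form an open subset of the tangent bundle, because
the family of functions is compact and being active is a closed condition. A
partition of unity therefore gives a smooth field of such vectors on $\{H>1\}$.
Along its flow, the right derivative of $H$ is the largest derivative of an active
function. On compact subsets of $\{H>1\}$, this is bounded above by a negative
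constant.

Let $c>1$. Since sublevel sets of $H$ are compact, every flow line starting in
$\{H\ge c\}$ reaches the level $c$ in finite time. This time depends continuously
on the starting point, since $H$ is strictly decreasing along flow lines. Thus
$\mc T(S)$ retracts onto $\{H\le c\}$, and this compact set is non-empty and
connected. The same is then true of the nested intersection
$\{H\le1\}=\bigcap_{c>1}\{H\le c\}$.
\end{proof}

\begin{Remark}
The inequality \eqref{eq:K} was used only when $\mu$ is a measured lamination. If
$\psi$ comes from an additive kernel, then it is continuous on currents. In that
case it is enough to assume $\psi\le\phi$ on simple closed curves.
\end{Remark}

We next prove Proposition \ref{prop:realize}:

\begin{proof}
For small $\eps>0$, the function $\eps l_0$ is lower and lies below $\phi$. By
Theorem \ref{thm:main}, some $Z$ has $l_Z\le\phi$. So we may assume $\nu\ne0$.

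For $c>1$, let $Z=Z_c$ maximize $l_Z(\nu)$ on the non-empty compact set
$\{l_Z\le c\phi\}$, and put $A=\{\mu\in\mc P:l_Z(\mu)=c\phi(\mu)\}$. A small move
in a direction on which $dl_Z(\mu)<0$ for all $\mu\in A$ stays in this set. So no
such direction has $dl_Z(\nu)>0$. As in Lemma \ref{lem:descent}, it follows that
$dl_Z(s\nu)=dl_Z(\nu')$, where $s\ge0$ and $\nu'$ is a finite non-negative
combination of elements of $A$, and $s$ and $\nu'$ are not both zero.

Proposition \ref{prop:tight} and Fact \ref{fact:injective} give
$s\nu=\nu'\ne0$. Hence $l_{Z_c}(\nu)=c\phi(\nu)$. Any accumulation point of $Z_c$
as $c\to1$ has the required properties.
\end{proof}

\subsection{From Lengths to Lipschitz Maps}

Following Gu\'eritaud and Kassel \cite{GK17}, we build Lipschitz maps by
Kirszbraun extension and averaging. Passing to a finite cover lets us avoid an
equivariant extension theorem. We use two known results:
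\begin{itemize}
\item A $1$-Lipschitz map from a subset of a complete Riemannian manifold of
curvature at least $-1$ to a complete $\CAT(-1)$ space has a $1$-Lipschitz
extension to the whole manifold \cite{LS97}. By rescaling the domain, the same
holds for $L$-Lipschitz maps when $L\ge1$.
\item Finite families of points in a complete $\CAT(0)$ space have barycentres,
which commute with isometries. The distance between the barycentres of $(w_i)$ and
$(w_i')$ is at most $\max_id_W(w_i,w_i')$ \cite{Stu03}.
\end{itemize}

\begin{Lemma}\label{lem:lipschitz}
Let $M$ and $W$ be as in Theorem \ref{thm:factor}. If $l_W\le l_M$, then there is
an equivariant $1$-Lipschitz map $\tilde M\to W$.
\end{Lemma}

\begin{proof}
Put $f_0(x)=g_xw$. By Lemmas \ref{lem:bounded-below}, \ref{lem:riemannian} and
\ref{lem:cat}, there is $C>0$ with $d_W(f_0(x),f_0(y))\le D_M(x,y)+C$. Fix $L>1$,
and set
\[
  R=\frac C{L-1},\qquad R'=\frac{2LR+2R+C}{L-1}.
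\]
Since $\Gamma$ is residually finite, it has a finite index subgroup $\Gamma'$ whose
non-trivial elements move every point of $\tilde M$ by at least $R'$. Let $N$ be a
maximal $\Gamma'$-invariant $R$-separated subset of $\tilde M$. Every point lies
within $R$ of $N$, and $f_0|_N$ is $L$-Lipschitz.

Let $f$ be a maximal $\Gamma'$-equivariant $L$-Lipschitz extension of $f_0|_N$.
Suppose that some point $p$ lies outside its domain, and extend $f$ to $p$ with
Lipschitz constant $L$. Choose $p'\in N$ within $R$ of $p$. For
$1\ne\gamma\in\Gamma'$,
\[
  d_W(f(p),\gamma f(p))\le2LR+D_M(p',\gamma p')+C
  \le D_M(p,\gamma p)+(L-1)R'\le L\,D_M(p,\gamma p).
\]
So the equivariant extension to $\Gamma'p$ is $L$-Lipschitz, which contradicts
maximality. Thus $f$ is defined everywhere. Sending $x$ to the barycentre of the
points $gf(g^{-1}x)$, for $g\Gamma'\in\Gamma/\Gamma'$, gives a $\Gamma$-equivariant
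$L$-Lipschitz map.

Let $\mc L_L$ be the set of all such maps. Choose a dense sequence $(p_i)$ in
$\Omega$, and give $\mc L_2$ the metric
$\big(\sum_i2^{-i}d_W(f(p_i),f'(p_i))^2\big)^{1/2}$. This is a complete $\CAT(0)$
space, whose geodesics are pointwise geodesics. It is bounded, because $f(o)$ lies
at bounded distance from the axes of two loxodromics with disjoint fixed point
sets. The sets $\mc L_L$, for $1<L\le2$, are nested, non-empty, closed and convex.
Hence they have a common point, which is the desired map.
\end{proof}

We now prove Theorem \ref{thm:factor}:

\begin{proof}
Clearly (3) implies (2), and (2) implies (1). Assume (1). By Lemmas
\ref{lem:riemannian} and \ref{lem:cat}, Theorem \ref{thm:main} gives $Z$ with
$l_W\le l_Z\le l_M$. Applying Lemma \ref{lem:lipschitz} to the pairs
$(M,\tilde Z)$ and $(Z,W)$ gives (3).
\end{proof}

\begin{Remark}
Neither curvature bound can be relaxed. If $X\in\mc T(S)$ and $c>1$, then no
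$Z\in\mc T(S)$ satisfies $l_Z\le l_X/c$ or $l_Z\ge c\,l_X$, because $d_{Th}\ge0$.
\end{Remark}

\section{Convex Geodesics}\label{sec:convex}

In this section, we prove Theorem \ref{thm:convex}. Put $L=e^T$, where
$T=d_{Th}(X,Y)$, and use the parameter $r=e^t\in[1,L]$. We walk backwards from $Y$
in small steps. Convexity asks that each new surface lie above the line through the
previous two. In order to arrive at $X$, it should also lie below the chord to $X$.
The first bound is a lower length function and the second is an upper one, so
Theorem \ref{thm:main} supplies each step.

\subsection{Discrete Geodesics}

\begin{Lemma}\label{lem:discrete}
Let $n\ge1$ and $r_k=1+k(L-1)/n$. There are $Z_0=X,Z_1,\dots,Z_n=Y$ in $\mc T(S)$
such that, for every $\gamma$, the sequence $l_{Z_k}(\gamma)$ is convex and the
sequence $l_{Z_k}(\gamma)/r_k$ is non-increasing.
\end{Lemma}

\begin{proof}
By downward induction on $k$, we construct $Z_k$ together with an affine map
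$r\mapsto E_k(r)$ from $\R$ to the space of functions on $\Gamma$, such that:
\begin{itemize}
\item $E_k(r_k)=l_{Z_k}$.
\item $E_k(r)$ is lower for $1\le r\le r_k$.
\item $E_k(1)\le l_X$.
\end{itemize}
Start with $Z_n=Y$ and $E_n(r)=(r/L)\,l_Y$. The conditions hold by Lemma
\ref{lem:combinations} and the definition of $L$.

Suppose that $Z_k$ and $E_k$ are given, with $k\ge1$. Let $C_k$ be the affine map
with $C_k(1)=l_X$ and $C_k(r_k)=l_{Z_k}$. Then $E_k\le C_k$ on $[1,r_k]$, and
$C_k(r_{k-1})$ is upper by Lemma \ref{lem:combinations}(3). By Theorem
\ref{thm:main}, there is $Z_{k-1}$ with
\[
  E_k(r_{k-1})\le l_{Z_{k-1}}\le C_k(r_{k-1}).
\]
When $k=1$ we take $Z_0=X$, which satisfies these inequalities.

Let $E_{k-1}$ be the affine map with values $l_{Z_{k-1}}$ at $r_{k-1}$ and $l_{Z_k}$
at $r_k$. By Lemma \ref{lem:combinations}(4), $E_{k-1}(r)$ is lower for
$r\le r_{k-1}$. The maps $E_k$, $E_{k-1}$ and $C_k$ agree at $r_k$ and are ordered
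at $r_{k-1}$. Hence
\begin{equation}\label{eq:ordered}
  E_k(r)\le E_{k-1}(r)\le C_k(r)\quad\text{for all }r\le r_k.
\end{equation}
Taking $r=1$ completes the induction.

By \eqref{eq:ordered}, the slope of $E_{k-1}$ is at most that of $E_k$, which gives
convexity. Taking $r=0$ in \eqref{eq:ordered} gives $E_{k-1}(0)\ge E_n(0)=0$ for
all $k$. So $E_{k-1}(r)/r$ is non-increasing for $r>0$, and in particular
$l_{Z_k}/r_k\le l_{Z_{k-1}}/r_{k-1}$.
\end{proof}

\subsection{Proving Theorem \ref{thm:convex}}

\begin{proof}
All the surfaces in Lemma \ref{lem:discrete} lie in the compact set
$\{l_Z\le L\,l_X\}$. Fix a non-principal ultrafilter on the integers $n$. For
$r\in[1,L]$, let $Z(r)$ be the limit along it of the surfaces $Z_k$ with
$k=\lfloor n(r-1)/(L-1)\rfloor$. Then $Z(1)=X$ and $Z(L)=Y$. Each function
$r\mapsto l_{Z(r)}(\gamma)$ is convex, and
\[
  d_{Th}(Z(r),Z(r'))\le\log(r'/r)\quad\text{for }r\le r'.
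\]
Since $d_{Th}(X,Y)=\log L$, the triangle inequality forces equality. So
$G(t)=Z(e^t)$ is a geodesic with the required convexity.

For any $O\in\mc T(S)$, the function
$r\mapsto e^{d_{Th}(O,Z(r))}=\sup_\gamma l_{Z(r)}(\gamma)/l_O(\gamma)$ is convex. It
attains its maximum at an endpoint, which proves the statement about balls.

Finally, let $1<r<L$. Finitely many length functions give smooth co-ordinates near
$Z(r)$, so the path has one-sided velocities $v_-$ and $v_+$ at $r$. By convexity,
no length increases to first order in the direction $v_--v_+$. Hence $v_-=v_+$.
Differentiable convex functions are $C^1$, so the path is $C^1$.
\end{proof}

\begin{Remark}
The last step shows that lengths cannot all be convex along a concatenation of
stretch paths that has a corner. We do not claim that the geodesic in Theorem
\ref{thm:convex} is unique, or that it agrees with the harmonic stretch line of
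\cite{PW22}.
\end{Remark}

\section{Domination in Higher Rank}\label{sec:higher}

In this section, we prove Theorem \ref{thm:higher}. It suffices to show that $\phi$
is upper. Indeed, we can then apply Proposition \ref{prop:realize} to the sum of
the curves in a pants decomposition, and equality on this sum forces equality on
each curve.

\subsection{Anosov Representations}

Let $V$ be a Euclidean vector space, and let $\tau:\Gamma\to\mathrm{PSL}(V)$ be
projective Anosov. We use the following standard properties \cite{GGKW17,BPS19}:
\begin{itemize}
\item $\log\|\tau(g)\|\ge\eps\,d(o,go)-C$ for some $\eps,C>0$.
\item There are boundary maps $\xi:\partial\HH^2\to\mathbb P(V)$ and
$\xi^*:\partial\HH^2\to\mathbb P(V^*)$ with
$\langle\xi^*(\zeta),\xi(\zeta')\rangle\ne0$ whenever $\zeta\ne\zeta'$.
\item As $go\to\zeta$, every accumulation point of $\tau(g)/\|\tau(g)\|$ has rank
one and image $\xi(\zeta)$. Every accumulation point of
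$\tau(g^{-1})/\|\tau(g^{-1})\|$ has rank one and kernel $\ker\xi^*(\zeta)$.
\end{itemize}
Using unit representatives of the boundary maps, define
\begin{align*}
  D_\tau(x,y)&=\log\|\tau(g_x^{-1}g_y)\|+\log\|\tau(g_y^{-1}g_x)\|,\\
  [\zeta,\zeta']&=\big|\langle\xi^*(\zeta),\xi(\zeta')\rangle\,
  \langle\xi^*(\zeta'),\xi(\zeta)\rangle\big|^{1/2}.
\end{align*}
Then $D_\tau$ is a pseudometric and a kernel, with length function
$\log\lambda_1(\tau(\gamma))+\log\lambda_1(\tau(\gamma^{-1}))$. We abbreviate
$[\zeta_i,\zeta_j]$ to $[ij]$.

\begin{Lemma}\label{lem:anosov}
Let $\kappa>0$. Suppose that every positively ordered quadruple
$\zeta_1,\dots,\zeta_4\in\partial\HH^2$ satisfies
\begin{equation}\label{eq:bracket}
  ([12][34])^\kappa+([23][14])^\kappa\le([13][24])^\kappa.
\end{equation}
Then $\kappa D_\tau$ is an upper kernel.
\end{Lemma}

\begin{proof}
The first property gives $l_{D_\tau}\ge2\eps l_0$. If $x\to\zeta$ and
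$z\to\zeta'\ne\zeta$, then composing the rank one limits shows that
\begin{equation}\label{eq:gromov}
  D_\tau(x,z)-D_\tau(x,o)-D_\tau(o,z)\to2\log[\zeta,\zeta'].
\end{equation}
Suppose that $D_\tau$ is not additive. Then there are triples $y\in[x,z]$, with
$y\in\Omega$, along which $D_\tau(x,z)-D_\tau(x,y)-D_\tau(y,z)\to-\infty$. By (K1),
both $x$ and $z$ leave every compact set. Along a subsequence they converge to
distinct boundary points, which contradicts \eqref{eq:gromov}.

By \eqref{eq:gromov}, the limit of $P_{\kappa D_\tau}$ along a crossing sequence is
the left side of \eqref{eq:bracket} divided by the right side. Exchanging $\zeta_1$
and $\zeta_3$ does not change this ratio, so we may assume that the quadruple is
positively ordered.
\end{proof}

The inequality \eqref{eq:bracket} is unaffected by rescaling the representatives of
$\xi(\zeta_i)$ and $\xi^*(\zeta_i)$, so we may check it in any convenient basis.

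\subsection{$\rho$ is Maximal}

Let $\rho:\Gamma\to\mathrm{Sp}(2n,\R)$ be maximal. By \cite{BILW05}, $\rho$ is Anosov
with respect to the stabilizer of a Lagrangian, and its boundary map sends positively
ordered triples to triples of maximal Maslov index. So $\tau=\Lambda^n\rho$ is
projective Anosov. Here $\xi(\zeta)$ is the Pl\"ucker vector of the Lagrangian at
$\zeta$, and $\xi^*(\zeta)$ is the wedge product with it.

Given a positively ordered quadruple, choose a symplectic basis in which the fourth
Lagrangian is $0\oplus\R^n$. The other three are then the graphs of symmetric matrices
$A_1,A_2,A_3$. Maximality says that $A_2-A_1$ and $A_3-A_2$ are definite of the same
sign. With the obvious representatives, $[i4]=1$ and $[ij]=|\det(A_j-A_i)|$ for
$i,j\le3$. For $\kappa=1/n$, the inequality \eqref{eq:bracket} becomes
\[
  |\det(A_2-A_1)|^{1/n}+|\det(A_3-A_2)|^{1/n}\le|\det(A_3-A_1)|^{1/n},
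\]
which is Minkowski's determinant inequality. The length function of $\frac1nD_\tau$ is
the function $\phi$ in Theorem \ref{thm:higher}(1), so that function is upper.

\subsection{$\rho$ is Hitchin}

Let $\rho:\Gamma\to\mathrm{PSL}(n,\R)$ be Hitchin, with $n\ge3$. Then $\tau=\rho$ is
projective Anosov \cite{Lab06}, and $\xi$ and $\ker\xi^*$ are the line and hyperplane
of a positive curve of flags \cite{FG06}. This means that, in a suitable basis, the
flags of a positively ordered quadruple are $F_-,uF_-,uvF_-,F_+$. Here $F_+$ and $F_-$
are the standard flag and its opposite, and $u$ and $v$ are upper triangular unipotent
matrices with all minors non-negative.

Put $u^*_{ij}=(-1)^{i+j}(u^{-1})_{ij}$ and $N(u)=(u_{1n}u^*_{1n})^{1/2}$. The matrix
$u^*$ also has non-negative minors. It has the same superdiagonal as $u$, and
$(uv)^*=v^*u^*$. We have $[i4]=1$, $[12]=N(u)$, $[23]=N(v)$ and $[13]=N(uv)$. So for
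$\kappa=\frac12$, we must show that
\begin{equation}\label{eq:hitchin}
  N(uv)\ge N(u)+N(v)+2\sqrt{N(u)N(v)}.
\end{equation}

Expanding the two matrix products gives
\[
  N(uv)^2=\Big(u_{1n}+v_{1n}+\sum_{k=2}^{n-1}u_{1k}v_{kn}\Big)
  \Big(u^*_{1n}+v^*_{1n}+\sum_{k=2}^{n-1}v^*_{1k}u^*_{kn}\Big).
\]
By the Cauchy--Schwarz inequality,
\[
  N(uv)\ge N(u)+N(v)+\sum_{k=2}^{n-1}\sqrt{p_kq_k},\qquad
  p_k=u_{1k}u^*_{kn},\quad q_k=v^*_{1k}v_{kn}.
\]
If $n=3$, then $p_2=u_{13}+u^*_{13}\ge2N(u)$, and likewise $q_2\ge2N(v)$. This gives
\eqref{eq:hitchin}. If $n\ge4$, then non-negativity of the $2\times2$ minors gives
\[
  p_2\ge u^*_{1n},\qquad q_2\ge v_{1n},\qquad
  p_{n-1}\ge u_{1n},\qquad q_{n-1}\ge v^*_{1n}.
\]
The terms $k=2$ and $k=n-1$ therefore add up to at least
$\sqrt{u^*_{1n}v_{1n}}+\sqrt{u_{1n}v^*_{1n}}\ge2\sqrt{N(u)N(v)}$, which again gives
\eqref{eq:hitchin}.

By Lemma \ref{lem:anosov}, the kernel $\frac12D_\rho$ is upper. Its length function is
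the function $\phi$ in Theorem \ref{thm:higher}(2), and this completes the proof of
Theorem \ref{thm:higher}. \qed

\end{document}
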